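# Maximum likelihood in the crossed logistic mixed model with an arbitrary design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study logistic regression with two crossed Gaussian random effects and an arbitrary pattern of observed cells. With known variances, we give a necessary and sufficient condition on the design for consistency of the maximum likelihood estimator (MLE). The same condition implies asymptotic normality of the studentized MLE and Wilks' theorem. With unknown variances, these limit theorems hold for the global MLE over a compact set, provided also that a positive fraction of rows meet two columns and a positive fraction of columns meet two rows. No balance, density or relative growth condition is needed.

## 1. Results

A *design* has $m$ rows, $n$ columns and $N$ observations. Observation $e$ has a row $i(e)$, a column $j(e)$ and a covariate $x_e\in\mathbb R^p$. A cell may contain any number of observations, including none. Let $u_i\sim N(0,\sigma^2)$ and $v_j\sim N(0,\tau^2)$ be independent, with $\sigma,\tau>0$. Given these effects, the responses $y_e\in\{0,1\}$ are independent and
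$$P(y_e=1\mid u,v)=h(\eta_e),\qquad \eta_e=x_e'\beta+u_{i(e)}+v_{j(e)},\qquad h(z)=\frac{e^z}{1+e^z}.$$
Write $p_\theta(y)$ for the marginal likelihood, $\ell(\theta)=\log p_\theta(y)$, and $\theta_0$ for the true parameter. Limits are taken along a sequence of designs. Throughout, $p$ is fixed and the covariates are uniformly bounded.

### Previous results

Jiang [1] introduced the subset argument. For the complete $m\times n$ design with an unknown intercept and known variances, he proved consistency of the MLE when $\log(m\vee n)=o(m\wedge n)$. He also gave sufficient conditions for consistency in more general models, which Ekvall and Jones [2] weakened.

The strongest result I know for crossed generalized linear mixed models is Jiang's proof of asymptotic normality [3]. It uses a second-order Laplace approximation of conditional expectations. Such an approximation relies on concentration of the random effects given the data, which fails when rows or columns have boundedly many observations. My description of [3] rests on its abstract, and I claim no novelty for the cases of Corollary 3 that it covers.

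Related limit theorems treat linear crossed models [4, 5] and generalized linear mixed models with independent clusters [6].

### New results

Put $w=(u,-v)$ and write $\eta=X\beta+Zw$. Row $e$ of $Z$ has $+1$ at $i(e)$ and $-1$ at $j(e)$. Define the explicit design matrix
$$J=X'(I+ZZ')^{-1}X .$$
For known variances, set $\theta=\beta$ and $B=J^{-1/2}$. For unknown variances, set $\theta=(\beta,\sigma^2,\tau^2)$ and $B=\operatorname{diag}(J^{-1/2},m^{-1/2},n^{-1/2})$. In both cases let
$$\theta_t=\theta_0+Bt,\qquad \Lambda(t)=\ell(\theta_t)-\ell(\theta_0),\qquad S=\nabla\Lambda(0),\qquad K=-\nabla^2\Lambda(0).$$
We prove the following three conclusions.

**(C1) Local asymptotic mixed normality.** Uniformly on bounded sets, $\Lambda(t)=t'S-\frac12t'Kt+o_P(1)$. The pair $(S,K)$ is tight. Under each of its subsequential limit laws, $K$ is almost surely positive definite and $S\mid K\sim N(0,K)$.

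**(C2) The global MLE.** With probability tending to one, the global maximizer $\hat\theta$ exists and is unique. It satisfies $B^{-1}(\hat\theta-\theta_0)=K^{-1}S+o_P(1)$.

**(C3) Wald and Wilks theorems.** Let $\hat I=-\nabla^2\ell(\hat\theta)$. For any sequence of nonrandom vectors $z\ne0$,
$$\frac{z'(\hat\theta-\theta_0)}{(z'\hat I^{-1}z)^{1/2}}\Rightarrow N(0,1),\qquad 2\{\ell(\hat\theta)-\ell(\theta_0)\}\Rightarrow\chi^2_{\dim\theta}.$$

**Theorem 1 (known variances).** *Let the parameter space be $\mathbb R^p$, and take any sequence of designs.*

*(a) If $\lambda_{\min}(J)\to\infty$, then (C1)–(C3) hold at every $\beta_0$.*

*(b) Otherwise, every sequence of estimators is inconsistent at Lebesgue-almost every $\beta_0$.*

**Theorem 2 (unknown variances).** *Let the parameter space be a compact set $\Theta\subset\mathbb R^p\times(0,\infty)^2$ with $\theta_0$ in its interior. Suppose that $m$, $n$ and $\lambda_{\min}(J)$ tend to infinity. Suppose also that, for some $c_0>0$:*

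*(D) at least $c_0m$ rows meet two or more columns, and at least $c_0n$ columns meet two or more rows.*

*Then (C1)–(C3) hold.*

Some condition like (D) is needed. If every row and column has one observation, the likelihood depends on the variances only through $\sigma^2+\tau^2$.

The new features are the sharp criterion in Theorem 1 and a limit theory that covers bounded-degree, sparse, dense and highly irregular designs, with arbitrary $m/n$. When most rows and columns have many observations, the limit is explicit.

**Corollary 3.** *In Theorem 2, suppose that cell counts are bounded. Suppose that the row counts $N_i$ and column counts $N^j$ satisfy $m^{-1}\sum_i1/N_i\to0$ and $n^{-1}\sum_j1/N^j\to0$. Then*
$$\big(\sqrt m(\hat\sigma^2-\sigma_0^2),\ \sqrt n(\hat\tau^2-\tau_0^2)\big)\Rightarrow N\big(0,\operatorname{diag}(2\sigma_0^4,2\tau_0^4)\big).$$
*If also $x_e'\beta=\mu$, all $N_i$ are equal and all $N^j$ are equal, then $(\hat\mu-\mu_0)/(\sigma_0^2/m+\tau_0^2/n)^{1/2}\Rightarrow N(0,1)$, asymptotically independently of the variance estimators.*

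To interpret $J$, define for $a\in\mathbb R^p$ the vectors $\rho=(I+ZZ')^{-1}Xa$ and $\alpha=Z'\rho$. Then
$$Xa=\rho+Z\alpha,\qquad a'Ja=\rho'Xa=|\rho|^2+|\alpha|^2, \tag{1}$$
and this decomposition of $Xa$ minimizes $|\rho|^2+|\alpha|^2$.

For the open problem solved in [1], $J=mn/(m+n+1)$. More generally, take an intercept-only design with cell counts at most $\bar c$. Let $k$ be the largest number of observations with pairwise distinct rows and columns. Then
$$k/3\le J\le k+\bar ck^2 .$$
For the lower bound, keep only those $k$ observations in the minimization. For the upper bound, let $\alpha$ be the signed indicator of a vertex cover of size $k$, which exists by König's theorem. So in this case a growing independent subset, as used in [1], is necessary as well as sufficient for consistency.

## 2. Preliminaries

Constants $c,C$ may depend on $p$, the covariate bound, $c_0$, the compact parameter sets in use and fixed tolerances. They do not change along the sequence of designs. It suffices to prove (C1)–(C3) along a further subsequence of an arbitrary subsequence. Except in the proof of Theorem 1(b), we assume $B\to0$.

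We use four standard facts.

- **Prékopa's theorem:** marginals of log-concave functions are log-concave.
- **The Brascamp–Lieb inequality [7]:** if $\pi\propto e^{-U}$ and $\nabla^2U\succ0$, then $\operatorname{Var}_\pi G\le\pi(\nabla G'(\nabla^2U)^{-1}\nabla G)$.
- **Burkholder's inequality:** for martingale differences $Y_i$ and $k\ge2$, $\|\sum Y_i\|_k^2\le C_k\sum\|Y_i\|_k^2$.
- **Morrey's inequality:** on a ball in $\mathbb R^d$, for $k>d$, the oscillation of $f$ is at most $C\|\nabla f\|_{L^k}$.

Write
$$b(z)=\log(1+e^z),\qquad D=\operatorname{diag}(\sigma^{-2}I_m,\tau^{-2}I_n),\qquad W=\operatorname{diag}(h'(\eta_e)).$$
Let $\pi$ be the conditional law of $w$ given $y$ under $\theta$. Since $\pi(G)$ is a conditional expectation, $\|\pi(G)\|_k\le\|G\|_k$ under $P_\theta$. Also
$$E_\theta[1/h'(\eta_e)]=E_\theta[2+2\cosh\eta_e]\le C.$$

Consider a direction $Bz=(a,\kappa_1,\kappa_2)$ with $|z|\le C$, and take $\rho,\alpha$ from (1). Let $\gamma\in\mathbb R^{m+n}$ equal $\kappa_1/\sigma^2$ on rows and $\kappa_2/\tau^2$ on columns. For known variances, set $\gamma=0$. Then
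$$|\rho|+|\alpha|+|\gamma|\le C,\qquad \|Xa\|_\infty+\|\gamma\|_\infty\to0. \tag{2}$$
Translating the integration variable by $\lambda\alpha$ gives $\ell(\theta+\lambda Bz)=\text{const}+\log\int e^{T(\lambda)}dw$, where
$$T(\lambda)=\sum_e\{y_e(\eta_e+\lambda\rho_e)-b(\eta_e+\lambda\rho_e)\}-\frac12\sum_i\Big\{\frac{D_i(w_i-\lambda\alpha_i)^2}{1+\lambda\gamma_i}+\log(1+\lambda\gamma_i)\Big\}.$$
Here $i$ runs over all $m+n$ coordinates. The derivatives of $T$ at zero are
$$\begin{aligned}
T_1&=\rho'(y-h(\eta))+\alpha'Dw+\tfrac12\textstyle\sum_i\gamma_i(D_iw_i^2-1),\\
T_2&=-\rho'W\rho-\textstyle\sum_i\{D_i(\alpha_i+\gamma_iw_i)^2-\tfrac12\gamma_i^2\},\\
T_3&=-\textstyle\sum_e\rho_e^3h''(\eta_e)+\sum_i\{3D_i\gamma_i(\alpha_i+\gamma_iw_i)^2-\gamma_i^3\}.
\end{aligned}$$
The first three directional derivatives of $\ell$ are therefore
$$\pi T_1,\qquad \pi T_2+\operatorname{Var}_\pi T_1,\qquad \pi T_3+3\operatorname{Cov}_\pi(T_1,T_2)+\pi\big((T_1-\pi T_1)^3\big). \tag{3}$$
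By (2) and Burkholder's inequality, each $T_l$ is bounded in every $L^k$. Hence $(S,K)$ is tight, and
$$E_{\theta_t}|\nabla\Lambda(t)|^k\le C_k\quad\text{uniformly for $\theta_t$ in a compact parameter set.} \tag{4}$$

The likelihood ratio of $\theta+Bz$ to $\theta$ is $\pi(e^{T(1)-T(0)})$. Jensen's inequality, the bound $b''\le1/4$ and a Gaussian integral bound its second moment by $\exp\{C(|\rho|^2+|\alpha|^2+|\gamma|^2)\}$, once $\|\gamma\|_\infty\le1/2$. Thus, eventually,
$$E_{\theta_t}(p_{\theta_{t'}}/p_{\theta_t})^2\le C_R\qquad(|t|,|t'|\le R). \tag{5}$$
In particular, these local laws are mutually contiguous. The corresponding Kullback–Leibler divergence is likewise at most
$$C(|\rho|^2+|\alpha|^2+|\gamma|^2). \tag{6}$$

## 3. A transport lemma valid for every design

The next lemma uses the Helffer–Sjöstrand representation [8]. Part (b) is a transport formula of the type used by Ball, Barthe and Naor [9]. Part (d) is the key estimate. It transfers the self-concordance $|h''|\le h'$ of logistic regression [10] to the marginal likelihood.

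Fix any design, any $y$ and any offset $o\in\mathbb R^N$, and put $\eta=o+Zw$. Let the entries of $D$ lie in $[d_0,1/d_0]$. Let $x=\rho+Z\alpha$ be any decomposition of a vector $x\in\mathbb R^N$, and put $\mathcal J=|\rho|^2+|\alpha|^2$. Let $\psi$ be smooth, with bounded derivatives of every order at least two. For small $\lambda$, define
$$\Xi_\lambda(w)=\sum_e\{y_e(\eta_e+\lambda x_e)-b(\eta_e+\lambda x_e)\}-\tfrac12w'Dw+\lambda\psi(w).$$
Put $f(\lambda)=\log\int e^{\Xi_\lambda}$, $\pi_\lambda\propto e^{\Xi_\lambda}$ and $\pi=\pi_0$.

**Lemma 4.** *There is a smooth vector field $\varphi$ with the following properties, where*
$$r=x+Z\varphi,\qquad \mathcal E=\pi\big(r'Wr+\varphi'D\varphi+\|\nabla\varphi\|_{HS}^2\big)$$
*and $C$ depends only on $d_0$.*

*(a) $\partial_\lambda\pi_\lambda(G)|_{\lambda=0}=\pi(\varphi'\nabla G)$ for smooth $G$ with bounded gradient.*

*(b) If $\psi=0$, then $f''(0)=-\mathcal E$.*

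*(c) $\mathcal E\le C(\mathcal J+\pi|\nabla\psi|^2)$.*

*(d) If $\|x\|_\infty$, $\sup_w\|\nabla\psi\|_\infty$ and $\sup_w\|\nabla^2\psi\|_{op}$ are at most $A$, where $A>0$, then*
$$|f'''(0)|\le C\{A+(A\mathcal J)^{1/3}\}\,\mathcal E .$$

**Proof.** *Construction.* Let $H=D+Z'WZ$, $\mathcal L=\Delta+\nabla\Xi_0\cdot\nabla$ and $\dot\Xi=\partial_\lambda\Xi_\lambda|_0$. Let $w_t$ be the diffusion with generator $\mathcal L$ started at $w$. Its Jacobian $Q_t$ with respect to $w$ solves $\dot Q_t=-H(w_t)Q_t$, so $\|Q_t\|\le e^{-d_0t}$. All derivatives of $H$ are bounded. By induction, the higher derivatives of the flow also decay exponentially.

Consequently $g(w)=\int_0^\infty\{E\dot\Xi(w_t)-\pi\dot\Xi\}\,dt$ is smooth and solves $-\mathcal Lg=\dot\Xi-\pi\dot\Xi$. Its derivatives grow at most linearly, and they are bounded if $\nabla\psi$ is bounded. These qualitative bounds justify the differentiations and integrations by parts below.

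Put $\varphi=\nabla g$ and $M=\nabla^2g$. Differentiation gives
$$\varphi(w)=E\int_0^\infty Q_t'\,(\nabla\psi-Z'Wx)(w_t)\,dt, \tag{7}$$
$$-\mathcal L\varphi+D\varphi+Z'Wr=\nabla\psi, \tag{8}$$
$$-\mathcal LM+HM+MH=\mathcal R,\qquad \mathcal R:=\nabla^2\psi-Z'\operatorname{diag}(h''(\eta_e)r_e)Z. \tag{9}$$

*Parts (a) and (c).* Part (a) follows from $\operatorname{Cov}_\pi(G,\dot\Xi)=-\pi(G\mathcal Lg)=\pi(\varphi'\nabla G)$. For (c), multiply (8) by $\varphi+\alpha$ and integrate. Since $Z(\varphi+\alpha)=r-\rho$,
$$\mathcal E=\pi\{\rho'Wr-\alpha'D\varphi+(\varphi+\alpha)'\nabla\psi\}\le\tfrac12\mathcal E+C(\mathcal J+\pi|\nabla\psi|^2).$$

*Change of variables.* Suppose that $\nabla\psi$ is bounded. For small $\lambda$, the map $w\mapsto w+\lambda\varphi(w)$ is a diffeomorphism. Hence $f(\lambda)=\log\int e^{F_\lambda}$, where
$$F_\lambda=\Xi_\lambda(w+\lambda\varphi)+\log\det(I+\lambda M).$$
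The derivative $\partial_\lambda F_\lambda|_0=\dot\Xi+\mathcal Lg$ is constant in $w$. In the analogue of (3), all variance, covariance and third central moment terms therefore vanish. This gives (b), and also
$$f'''(0)=\pi\Big\{-\sum_eh''(\eta_e)r_e^3+3\varphi'\nabla^2\psi\,\varphi+2\operatorname{tr}M^3\Big\}.$$
Since $|h''|\le h'$, part (d) follows once we prove
$$\sup_w\|r\|_\infty+\sup_w\|M\|_{op}\le C\zeta,\qquad \zeta=A+(A\mathcal J)^{1/3}.$$

*Bound on $r$.* Truncate the integral in (7) at a finite time and reverse time. For each diffusion path, the truncated integral is the terminal value of the solution to
$$\dot\xi=-D\xi-Z'W_t(x+Z\xi)+q_t,\qquad \xi(0)=0.$$
Here $W_t$ is diagonal with entries in $(0,1/4]$, $\|q_t\|_\infty\le A$, and both are continuous in $t$. By linearity we may treat $x$ and $q$ separately. The matrix $Z'W_tZ$ is a graph Laplacian. So when $x=0$, the maximum principle gives $\|\xi\|_\infty\le A/d_0$.

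Now let $q=0$. With $\chi=\xi+\alpha$,
$$\tfrac12\partial_t|\chi|^2=-\chi'D(\chi-\alpha)-(Z\chi)'W_t(\rho+Z\chi)\le-\tfrac{d_0}2|\chi|^2+C\mathcal J .$$
Hence $|\xi|\le\Gamma:=C\sqrt{\mathcal J}$ at all times.

Let $s_k=\max_{|I|\le k}\sum_{i\in I}\xi_i$, the sum of the $k$ largest positive parts. Set
$$k_0=\lfloor(2\Gamma/A)^{2/3}\rfloor+1,\qquad \Phi_k=Ak(2k_0-k)/2.$$
We claim that $s_k<\Phi_k$ at all times, for $1\le k\le k_0$. This holds initially. It always holds for $k=k_0$, because $s_{k_0}\le\sqrt{k_0}\,\Gamma<\Phi_{k_0}$.

Suppose that equality first occurs at some time, for an index $k<k_0$, and let $I$ be a maximizing set. Every entry in $I$ is at least $s_k-s_{k-1}\ge\Phi_k-\Phi_{k-1}>0$. Every entry outside $I$ is at most $s_{k+1}-s_k\le\Phi_{k+1}-\Phi_k$. The gap between the two groups is thus at least $2\Phi_k-\Phi_{k-1}-\Phi_{k+1}=A$. Only observations with exactly one endpoint in $I$ contribute to the derivative of the sum over $I$, so
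$$\partial_t\sum_{i\in I}\xi_i=-\sum_{i\in I}D_i\xi_i-\sum_{e\text{ crossing}}(W_t)_{ee}(\xi_{\rm in}-\xi_{\rm out}\pm x_e)<0.$$
Then $s_k>\Phi_k$ slightly earlier, a contradiction.

It follows that $\max_i\xi_i\le\Phi_1\le Ak_0\le C\zeta$. The same argument applies to $-\xi$. Hence $\|\varphi\|_\infty$ and $\|r\|_\infty$ are at most $C\zeta$.

*Bound on $M$.* We now have $-C\zeta H\preceq\mathcal R\preceq C\zeta H$. Itô's formula and (9) give $M(w)=E\int_0^\infty Q_t'\mathcal R(w_t)Q_t\,dt$. Since $\int_0^\infty Q_t'H(w_t)Q_t\,dt=I/2$, we obtain $\|M\|_{op}\le C\zeta$. ∎

## 4. Quadratic expansion

**Proposition 5.** *For every $R$, $\sup_{|t|\le R}\|\nabla^2\Lambda(t)+K\|\to0$ in $P_{\theta_0}$-probability.*

**Proof.** Take $\theta=\theta_t$ with $|t|\le R$, and a direction $Bz$ with $|z|=1$. Apply Lemma 4 with $o=X\beta$, $x=Xa$ and
$$\psi(w)=\sum_i\gamma_iD_iL^2\{1-\cos(w_i/L)\},\qquad L=(m\wedge n)^{1/4}.$$
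Part (d) applies with $A\to0$ and $\mathcal J\le1$. By (c), $\mathcal E\le C+C\pi(\sum\gamma_i^2w_i^2)$, which is bounded in every $L^k(P_\theta)$. Hence $f'''(0)\to0$ in every $L^k(P_\theta)$.

For known variances, $f'''(0)$ is exactly the third directional derivative of $\ell$. For unknown variances, translate by $\lambda\alpha$ as in Section 2. Then $f'''(0)$ is given by (3) with $T_l$ replaced by
$$\begin{aligned}
\tilde T_1&=\rho'(y-h(\eta))+\alpha'Dw+\psi,\\
\tilde T_2&=-\rho'W\rho-\alpha'D\alpha-2\alpha'\nabla\psi,\\
\tilde T_3&=-\textstyle\sum_e\rho_e^3h''(\eta_e)+3\alpha'\nabla^2\psi\,\alpha .
\end{aligned}$$
Each difference $T_l-\tilde T_l$ is a sum of independent functions of the $w_i$. After centering, the first two differences have $L^k$ norms $O(L^{-2})$ and $O(\|\gamma\|_\infty)$. The third has norm $O(\|\gamma\|_\infty)$ without centering. The last expression in (3) is unchanged by adding constants to $T_1$ or $T_2$. By Hölder's inequality, the third directional derivative of $\ell$ therefore also tends to zero in every $L^k(P_\theta)$.

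These bounds are uniform in $t$ and $z$. Polarization and (5) give $\sup_{|t|\le R}E_{\theta_0}\|\nabla^3\Lambda(t)\|^k\to0$. Integrate over the ball and apply Morrey's inequality. ∎

## 5. Mixed normality

A quadratic expansion with random $K$ does not by itself imply a normal limit. We also need the law of $K$ to be insensitive to local changes of the parameter, as in Sweeting's criterion [11]. We prove this by a coupling based on the geometric extreme stability of the logistic law (Marshall and Olkin [12]).

**Proposition 6.** *Under every subsequential limit law of $(S,K)$, we have $K\succeq0$ and $S\mid K\sim N(0,K)$.*

**Proof.** Fix $t$ with positive variance coordinates and write $Bt=(a^\circ,\kappa_1^\circ,\kappa_2^\circ)$. Independently of $w$, draw $w^\circ\sim N(0,\operatorname{diag}(\kappa^\circ_1I_m,\kappa^\circ_2I_n))$. For known variances, $t$ is arbitrary and $w^\circ=0$. Put
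$$\xi=Xa^\circ+Zw^\circ,\qquad A=\|\xi\|_\infty.$$
Since $\kappa_1^\circ=O(m^{-1/2})$ and $\kappa_2^\circ=O(n^{-1/2})$, the usual bound on Gaussian maxima gives $Ee^{2A}\to1$. In particular $E[Ae^A]\to0$.

*Step 1: the coupling.* Given $w^\circ$, let $\nu_e\in\{1,2,\dots\}$ be independent geometric variables with means $e^{|\xi_e|}$. Under a parameter $\theta$, draw $\nu_e$ conditionally independent Bernoulli$(h(\eta_e))$ replicates of each observation $e$. Let $y_e$ be the first replicate. Let $\tilde y_e$ be the maximum of the replicates if $\xi_e\ge0$, and their minimum otherwise.

Summing a geometric series gives $P(\tilde y_e=1\mid w,w^\circ)=h(\eta_e+\xi_e)$. Therefore
$$y\sim P_\theta,\qquad \tilde y\sim P_{\theta+Bt}.$$

Fix $t'$ and a unit vector $z$, and take $\theta=\theta_{t'}$. Let $\rho,\alpha,\gamma$ correspond to the direction $Bz$. Denote the scores in this direction as follows:

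- $\mathcal S^+$ for observing $w^\circ$, $\nu$ and all replicates;
- $\mathcal S^0$ for observing $y$;
- $\mathcal S^1$ for observing $(w^\circ,\tilde y)$;
- $\mathcal S^2$ for observing $\tilde y$.

The score of coarser data is the conditional expectation of the score of finer data. We show that $E(\mathcal S^0-\mathcal S^2)^2\to0$.

*Step 2: the replicates add little information.* Condition on $w^\circ$. Let $I(o,\nu)$ be the directional Fisher information when the linear predictor has an extra offset $o$ and the multiplicities are $\nu$. Apply Lemma 4 to the replicated design, with $\psi=\frac12\sum\gamma_iD_iw_i^2$. To first order in $\lambda$, $\pi_\lambda$ is the conditional law of $w$ under $\theta+\lambda Bz$.

One further replicate of $e$ has predictive success probability $P_e=\pi h(\eta_e)$. By (a), its derivative is $\dot P_e=\pi(h'(\eta_e)r_e)$. Jensen's inequality gives $\pi h'(\eta_e)\le P_e(1-P_e)$. The chain rule for Fisher information and Cauchy–Schwarz now yield
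$$I(o,\nu+1_e)-I(o,\nu)=E\frac{\dot P_e^2}{P_e(1-P_e)}\le E\,\pi(h'(\eta_e)r_e^2).$$
By (c),
$$\sum_e\nu_e\{I(o,\nu+1_e)-I(o,\nu)\}\le E\mathcal E\le C\Big(1+\sum_e\nu_e\rho_e^2\Big).$$

Realize $\nu_e$ as the value at time one of a Yule process that starts at $1$ and jumps at rate $|\xi_e|\nu_e$. Dynkin's formula and the last display give the second inequality in
$$I(o+\xi,\mathbf 1)\le E_\nu I(o,\nu)\le I(o,\mathbf 1)+CAe^A.$$
The first inequality is data processing, by Step 1. Use this with $(o,\xi)$ equal to $(0,\xi)$ and to $(\xi,-\xi)$. It follows that $E_\nu I(0,\nu)$ exceeds each of $I(0,\mathbf 1)$ and $I(\xi,\mathbf 1)$ by at most $CAe^A$. Averaging over $w^\circ$,
$$E(\mathcal S^+-\mathcal S^0)^2+E(\mathcal S^+-\mathcal S^1)^2\le CE[Ae^A]\to0.$$

*Step 3: forgetting $w^\circ$ loses little information.* By Prékopa's theorem, $p_\theta(\tilde y\mid w^\circ)$ is log-concave in $w^\circ$. The Brascamp–Lieb inequality for the law of $w^\circ$ given $\tilde y$ gives
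$$E(\mathcal S^1-\mathcal S^2)^2\le(\kappa_1^\circ\vee\kappa_2^\circ)\,E|\nabla_{w^\circ}\mathcal S^1|^2.$$
Let $\pi$ now be the law of $w$ given $(w^\circ,\tilde y)$. Translating the integration variable shows that $\nabla_{w^\circ}\log p_\theta(\tilde y\mid w^\circ)=D\pi(w)$. Differentiating in the direction $Bz$ and using (a),
$$\nabla_{w^\circ}\mathcal S^1=D\pi(\varphi)-\operatorname{diag}(\gamma)D\pi(w).$$
This has bounded second moment, by (c) and (2). Hence $E(\mathcal S^1-\mathcal S^2)^2\to0$.

*Step 4: conclusion.* We have proved that, under the parameter $\theta_{t'}$,
$$\nabla\Lambda(t';y)-\nabla\Lambda(t'+t;\tilde y)\to0\quad\text{in probability.} \tag{10}$$
Apply (6) to the replicated design, using $E\nu_e\le C$. The enlarged experiment has bounded Kullback–Leibler divergence between $\theta_0$ and $\theta_{t'}$. For any event $G$,
$$P(G)\log(1/Q(G))\le KL(P\|Q)+\log2. \tag{11}$$
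So (10) also holds under $\theta_0$.

Subtract (10) at $t'=0$ from (10) at each coordinate vector. Proposition 5, which also applies to $\tilde y$ by contiguity, gives $K(y)-K(\tilde y)\to0$. Thus $E_{\theta_t}g(K)-E_{\theta_0}g(K)\to0$ for every bounded Lipschitz $g$.

By (5), $e^{\Lambda(t)}$ is uniformly integrable. Every limit law therefore satisfies
$$E[g(K)e^{t'S-t'Kt/2}]=Eg(K).$$
That is, $E[e^{t'S}\mid K]=e^{t'Kt/2}$ for $t$ in a nonempty open set. Convexity of log-Laplace transforms gives $K\succeq0$. Uniqueness of Laplace transforms gives $S\mid K\sim N(0,K)$. ∎

## 6. Proof of Theorem 1

We first reduce both theorems to the following localization statement.

**(L)** For each $\varepsilon>0$ there is $R$ such that, eventually, with probability at least $1-\varepsilon$, we have $\Lambda(t)\le-1$ for all $|t|\ge R$ with $\theta_t$ in the parameter space.

**Lemma 7.** *(L) implies (C1)–(C3).*

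**Proof.** Proposition 5 gives the expansion in (C1). Add the expansions at $t$ and $-t$ for $|t|=R$. With probability at least $1-\varepsilon-o(1)$, this gives $\lambda_{\min}(K)\ge R^{-2}$. Together with Proposition 6, this proves (C1).

With the same probability, $\Lambda$ is strictly concave on $\{|t|\le R\}$ and has its global maximum at an interior point $\hat t$. There $0=S-K\hat t+o_P(1)$, which proves (C2).

Finally, $B\hat IB=K+o_P(1)$. Put $\bar z=Bz/|Bz|$. Up to $o_P(1)$, the two statistics in (C3) equal
$$\bar z'K^{-1}S/(\bar z'K^{-1}\bar z)^{1/2}\qquad\text{and}\qquad S'K^{-1}S.$$
Pass to a subsequence on which $\bar z$ and the law of $(S,K)$ converge, and condition on $K$ in the limit. ∎

**Proof of Theorem 1(a).** Let $|z|=1$ and $a=J^{-1/2}z$. Apply Lemma 4 with $x=Xa$ and $\psi=0$. By (1), $1=\rho'x=\rho'r-\alpha'\varphi$. Cauchy–Schwarz and part (b) give
$$1\le\pi(\rho'W^{-1}\rho+\alpha'D^{-1}\alpha)\cdot z'Kz .$$
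The first factor is a positive semidefinite quadratic form in $z$, and its trace has bounded expectation. Hence $1/\lambda_{\min}(K)=O_P(1)$.

By Proposition 5, for large $R$ we have $\Lambda(t)\le-R$ on $|t|=R$ with probability at least $1-\varepsilon$, eventually. Part (b) also shows that $\ell$ is concave in $\beta$. On the same event, therefore,
$$\ell(\beta_0+J^{-1/2}t,\sigma_0^2,\tau_0^2)-\ell(\beta_0,\sigma_0^2,\tau_0^2)\le-|t|\qquad\text{for all }|t|\ge R. \tag{12}$$
This proves (L). ∎

**Proof of Theorem 1(b).** Along a subsequence there are unit vectors $a$ with $a'Ja\le C$. Suppose that an estimator $\tilde\beta$ is consistent on a set of positive measure. By Egorov's theorem, $E_\beta(|\tilde\beta-\beta|\wedge1)\to0$ uniformly on some set $\mathcal B$ of positive measure. By Steinhaus' theorem, $\mathcal B-\mathcal B$ contains a closed ball of some radius $3\varepsilon>0$ about zero.

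For each design, choose $\beta_1,\beta_2\in\mathcal B$ with $\beta_2-\beta_1=3\varepsilon a$. The event $\{|\tilde\beta-\beta_1|\le\varepsilon\}$ has probability tending to one under $\beta_1$ and to zero under $\beta_2$. But the bound (6), which is uniform in $\beta$, shows that $KL(P_{\beta_1}\|P_{\beta_2})$ is bounded. This contradicts (11). ∎

## 7. Proof of Theorem 2

The log-likelihood is no longer concave. Following Jiang's subset idea [1], we construct tests from parts of the data. They must detect each variance at its own rate, even when $m$ and $n$ have different orders.

Let $\Theta^+\subset\mathbb R^p\times(0,\infty)^2$ be a compact box containing $\Theta$ in its interior. Pass to a subsequence on which $m/n$ converges in $[0,\infty]$. For $\theta\in\Theta^+$, put
$$a=\beta-\beta_0,\qquad s_R=\log(\sigma/\sigma_0),\qquad s_C=\log(\tau/\tau_0),$$
$$\delta_R=\sqrt m\,|s_R|,\qquad \delta_C=\sqrt n\,|s_C|,\qquad \delta^2=\delta_R^2+\delta_C^2.$$
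For an event $G$, define the overlap
$$\mathcal O_G(\theta)=\sum_{y\in G}\min\{p_{\theta_0}(y),p_\theta(y)\}.$$
For every test of $\theta_0$ against $\theta$, the overlap is at most $P_{\theta_0}(G,\text{reject})+P_\theta(G,\text{accept})$.

**Lemma 8.** *Along a further subsequence, the following holds for every $\varepsilon>0$. There are $\kappa>0$ and events $G_C$, not depending on $\theta$, such that eventually $P_{\theta_0}(G_C)\ge1-\varepsilon$ and*
$$\mathcal O_{G_C}(\theta)\le C_k\delta_C^{-k}\qquad\text{for every }k,$$
*uniformly over $\theta\in\Theta^+$ satisfying either (i) $|s_R|\le|s_C|$, or (ii) $m/n\to0$ and $\delta_R\le\kappa\delta_C$.*

**Proof.** *Step 1: choosing the data.* In each of $n_1\ge c_0n$ columns, choose a *pair* of observations from distinct rows. Let $k_i$ be the number of pairs that use row $i$, so $\sum k_i=2n_1$.

By a diagonal argument, assume that $(2n_1)^{-1}\sum_{k_i\le L}k_i$ converges for each integer $L$. These limits increase with $L$. We can therefore choose a fixed $L$, and $L'\to\infty$ slowly enough, so that eventually
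$$\sum_{L<k_i\le L'}k_i\le n_1/4.$$
Call row $i$ *light* if $k_i\le L$ and *heavy* if $k_i>L'$. The set $\mathcal H$ of heavy rows satisfies $|\mathcal H|\le m$ and $|\mathcal H|=o(n)$.

Assign to each heavy row $d_i=\lfloor k_i/8\rfloor$ of its pairs, with no pair assigned twice. Hall's theorem permits this, since any set of rows meets at least half as many pairs as the sum of its $k_i$. From each pair assigned to row $i$, keep only the observation in row $i$. Call these the *training observations*. They use at most $n_1/4$ pairs.

At least $n_1/2$ unassigned pairs have only light or heavy rows. Greedily select at least $n_1/(4L)$ of them so that no two share a light row. If $m/n\to0$, discard the at most $m$ selected pairs that have a light row. At least $cn$ *test pairs* remain. All training observations and test pairs lie in different columns.

Call a heavy row *balanced* if the mean of its training responses lies in $[\varepsilon_0,1-\varepsilon_0]$. Call a test pair *usable* if all its heavy rows are balanced. Let $G_C$ be the event that at least half the test pairs are usable.

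Given $u_i$, the training responses in row $i$ are independent, and $\min_i d_i\to\infty$. Restricting $u_i$ to a large interval and applying Chebyshev's inequality shows that, for small $\varepsilon_0$, each heavy row is eventually unbalanced with probability at most $\varepsilon/4$. Markov's inequality gives $P_{\theta_0}(G_C)\ge1-\varepsilon$.

*Step 2: an easy case.* Under either (i) or (ii), eventually
$$|\mathcal H|(s_R^2+s_C^2)\le2\kappa^2\delta_C^2.$$
Let $\Delta_i$ be the maximum of $|x_e'a|$ over the training observations of row $i$, and select one maximizer for each heavy row. The selected observations have distinct rows and columns, so they are independent.

Put $g_\tau(z)=Eh(z+\tau\mathcal N)$, where $\mathcal N$ is standard normal. The selected observations have success probabilities $g_{\sqrt{\sigma^2+\tau^2}}(x_e'\beta)$. The squared distance between these probability vectors under $\theta$ and $\theta_0$ is at least
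$$c\sum_{i\in\mathcal H}\Delta_i^2-C|\mathcal H|(s_R^2+s_C^2).$$
If $\sum\Delta_i^2\ge C'\kappa^2\delta_C^2$ for a large constant $C'$, the product formula for Hellinger affinity bounds the overlap by $e^{-c\kappa^2\delta_C^2}$. We may therefore assume that
$$\sum_{i\in\mathcal H}\bar\Delta_i^2\le C\kappa^2\delta_C^2,\qquad \bar\Delta_i=\Delta_i+|s_R|+|s_C|. \tag{13}$$
Until $\kappa$ is fixed in Step 5, no constant depends on it.

*Step 3: conditioning on the training data.* Fix training responses in $G_C$. Consider the parameter path
$$(\beta_0+\lambda a,\ \sigma_0^2e^{2\lambda s_R},\ \tau_0^2e^{2\lambda s_C}),\qquad 0\le\lambda\le1.$$
In Steps 3 and 4, $\beta,\sigma,\tau$ denote the values along this path, and a dot denotes $\partial_\lambda$.

Given the training data, the row effects and test-column effects are independent. Light rows and test columns keep their Gaussian laws. A heavy row has density proportional to $e^{-U_i}$, where
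$$U_i(u)=\frac{u^2}{2\sigma^2}-\sum_{e\text{ training in }i}\log g_\tau\big((2y_e-1)(x_e'\beta+u)\big).$$

We need three properties of $\log g_\tau$, all uniform for $\tau$ in a compact set.

- Its derivatives in $(z,\tau)$ of positive order are bounded, because $|h^{(l)}|\le C_lh$ and $\partial_\tau g_\tau=\tau g_\tau''$.
- Its second derivative is at most $-c$ on compact sets of $z$. This follows from Lemma 4(b) for one observation, and continuity.
- Its first derivative is positive and decreases to zero as $z\to\infty$.

For a balanced row, these facts show that the minimizer $u_i^*$ of $U_i$ is bounded. They also give $0<U_i''\le Cd_i$ everywhere and $U_i''\ge cd_i$ on $[u_i^*-1,u_i^*+1]$. Consequently
$$E|u_i-u_i^*|^k\le C_kd_i^{-k/2}. \tag{14}$$
Moreover $|\partial_u\dot U_i|\le C\bar\Delta_i(d_i+|u|)$, so
$$\operatorname{sd}(\dot U_i(u_i))\le C\bar\Delta_i\sqrt{d_i}. \tag{15}$$

*Step 4: one usable pair.* Label its two observations, and their rows, by $l=1,2$. Let $v\sim N(0,\tau^2)$ be its column effect. For offsets $\mu_l$, define
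$$G_l(v)=E_{u_l}h(\mu_l+u_l+v),\qquad P_l=EG_l(v),\qquad q=E[G_1(v)G_2(v)].$$
Set $\mu_l(1)=x_l'(\beta_0+a)$, and choose $\mu_l(\lambda)$ so that $P_l$ is constant along the path. These functions are smooth by the implicit function theorem. They are bounded, since $E|u_l+v|\le C$ and $P_l\in[c,1-c]$. Hence $E[G_1'G_2']\ge c$.

Put $\sigma_l=\sigma$ for a light row and $\sigma_l=0$ for a heavy row. We claim that
$$\dot G_l=\zeta_lG_l'+s_R\sigma_l^2G_l''+e_l, \tag{16}$$
where $\zeta_l$ does not depend on $v$, $e_l=0$ for a light row, and $\|e_l\|_\infty\le C\bar\Delta_l/\sqrt{d_l}$ for a heavy row.

For a light row, (16) is the heat equation. For a heavy row,
$$\dot G_l=\dot\mu_lG_l'-\operatorname{Cov}\big(h(\mu_l+u_l+v),\dot U_l\big).$$
By (14) and Taylor's formula, $h(\mu_l+u_l+v)-G_l'(v)u_l$ has standard deviation $O(1/d_l)$, uniformly in $v$. Now (15) proves the claim.

Gaussian differentiation gives $\dot P_l=E\dot G_l+s_C\tau^2EG_l''$ and
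$$\dot q=E[\dot G_1G_2+G_1\dot G_2]+s_C\tau^2E(G_1G_2)''.$$
Insert (16), and use $\dot P_l=0$ to eliminate $\zeta_l$. The result is
$$\dot q=E[G_1'G_2']\sum_{l=1}^2\{s_C\tau^2-\omega_l(s_R\sigma_l^2+s_C\tau^2)\}+O(\|e_1\|_\infty+\|e_2\|_\infty), \tag{17}$$
where
$$\omega_l=\frac{E[G_l'G_{3-l}]\,EG_l''/EG_l'-E[G_l''G_{3-l}]}{E[G_1'G_2']}.$$

To bound $\omega_l$, put $V=-\log G_l'$. We have
$$0\le V''\le1/(2+\sigma_l^2).$$
The lower bound is Prékopa's theorem. For the upper bound, note that $(\log h')''\ge-1/2$, and that a lower bound on the second logarithmic derivative is preserved by mixtures. This settles the heavy case. In the light case, first substitute $u=z-v\sigma^2/(2+\sigma^2)$ in the Gaussian integral defining $G_l'$. Each integrand then has second logarithmic derivative in $v$ at least $-1/(2+\sigma^2)$.

Under the probability density proportional to $G_l'(v)e^{-v^2/(2\tau^2)}$, integration by parts gives
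$$\omega_l=\frac{\operatorname{Cov}(G_{3-l},V')}{\operatorname{Cov}(G_{3-l},V'+v/\tau^2)}.$$
Let $\bar\omega=\tau^2/(\tau^2+\sigma_l^2+2)$. The functions $G_{3-l}$, $V'$ and $\bar\omega(V'+v/\tau^2)-V'$ are nondecreasing. Nondecreasing functions have nonnegative covariance, so $0\le\omega_l\le\bar\omega$.

Under (i) we have $|s_R|\le|s_C|$, and under (ii) we have $\sigma_l=0$. In either case, each summand in (17) has the sign of $s_C$ and absolute value at least $2\bar\omega|s_C|$. Integrating,
$$\operatorname{sign}(s_C)\{q(1)-q(0)\}\ge c|s_C|-C\sum_{l\text{ heavy}}\bar\Delta_l/\sqrt{d_l}. \tag{18}$$

Finally, at $\lambda=0$, change the offsets one at a time from $x_l'\beta_0$ to $\mu_l(0)$. Each change in $G_l$ has constant sign, and $0\le G_{3-l}\le1$. So the change in $q$ is $\vartheta_l$ times the change in $P_l$, for some $\vartheta_l\in[0,1]$. It follows that the conditional mean of
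$$y_1y_2-\vartheta_1y_1-\vartheta_2y_2 \tag{19}$$
under $\theta$, minus its conditional mean under $\theta_0$, is exactly $q(1)-q(0)$.

*Step 5: the test.* Let $Y$ be the sum of (19) over the usable pairs. Row $i$ occurs in at most $k_i$ of them, and $k_i\le16d_i$ for heavy rows. By (18), Cauchy–Schwarz and (13), the two conditional means of $Y$ differ by at least
$$cn|s_C|-C\sum_{i\in\mathcal H}\sqrt{k_i}\,\bar\Delta_i\ge(c-C\kappa)\sqrt n\,\delta_C.$$
Fix $\kappa$ so that $C\kappa\le c/2$.

Reveal first the row effects and then the test pairs. Burkholder's inequality and (14) give, under either conditional law,
$$\|Y-EY\|_k^2\le C_k\Big(n+\sum_{i\in\mathcal H}k_i^2/d_i\Big)\le C_kn.$$
Thresholding $Y$ midway between its two means gives conditional error probabilities at most $C_k\delta_C^{-k}$. Integrate over the training responses in $G_C$. ∎

**Completion of the proof of Theorem 2.** Let $G_R$ be the event from Lemma 8 with rows and columns interchanged. Then
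$$\mathcal O_{G_C\cap G_R}(\theta)\le C_k(1+\delta)^{-k}\qquad(\theta\in\Theta^+). \tag{20}$$
There are three cases.

- If $m\asymp n$, use the test for the larger of $|s_R|$ and $|s_C|$.
- If $m/n\to0$, use the column test when $\delta_R\le\kappa\delta_C$. Otherwise $\delta_R\ge c\delta$ and eventually $|s_R|\ge|s_C|$, so the row test applies.
- The case $n/m\to0$ is symmetric.

Let $G_\beta$ be the event (12), with radius $R_1$, and put $G=G_\beta\cap G_C\cap G_R$. Then $P_{\theta_0}(G)\ge1-3\varepsilon$ eventually. Write $\theta=\theta_t$, and let $t_\beta$ be the first $p$ coordinates of $t$. On $\Theta^+$ we have $|t|\asymp|t_\beta|+\delta$.

For $|t_\beta|\ge R_1$, (12) gives $P_{(\beta,\sigma_0^2,\tau_0^2)}(G_\beta)\le e^{-|t_\beta|}$. Fix an exponent $q>1$ close enough to one. The ratio of the Gaussian densities of $w$ under $\theta$ and $\theta_0$ then has $L^q$ norm at most $e^{C\delta^2}$, uniformly on $\Theta^+$. Hölder's inequality gives
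$$P_\theta(G_\beta)\le\exp(-c|t_\beta|+C\delta^2).$$
Use this bound when $|t_\beta|\ge R_1+C'\delta^2$, with $C'$ large. Otherwise $|t|\le C(1+\delta^2)$, and we use (20). In both cases $\mathcal O_G(\theta_t)\le C_k(1+|t|)^{-k}$ for every $k$. By Cauchy–Schwarz, it follows that for every $k$,
$$E_{\theta_0}[1_Ge^{\Lambda(t)/2}]\le\{2\mathcal O_G(\theta_t)\}^{1/2}\le C_k(1+|t|)^{-k}. \tag{21}$$

We pass to the supremum in the manner of Ibragimov and Has'minskii [13]. Fix $l>p+2$. Morrey's inequality, applied to $e^{\Lambda/(2l)}$, gives
$$e^{\Lambda(t)/2}\le C\int_{|s-t|\le1}e^{\Lambda(s)/2}(1+|\nabla\Lambda(s)|^l)\,ds .$$
If $\theta_t\in\Theta$, then eventually every $\theta_s$ here lies in $\Theta^+$. By Hölder's inequality,
$$E_{\theta_0}\big[1_Ge^{\Lambda(s)/2}(1+|\nabla\Lambda(s)|^l)\big]\le\big(E_{\theta_0}1_Ge^{\Lambda(s)/2}\big)^{1/2}\big(E_{\theta_s}(1+|\nabla\Lambda(s)|^l)^4\big)^{1/4}.$$
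Combining this with (4) and (21),
$$E_{\theta_0}\Big[1_G\sup_{|t|\ge R,\ \theta_t\in\Theta}e^{\Lambda(t)/2}\Big]\le C\int_{|s|\ge R-1}(1+|s|)^{-p-3}\,ds .$$
The right side tends to zero as $R\to\infty$. Markov's inequality proves (L), and Lemma 7 finishes the proof. ∎

## 8. Proof of Corollary 3

Work at $\theta_0$. If $\nabla G=Z'q+z$, then the Brascamp–Lieb and Cauchy–Schwarz inequalities give
$$\operatorname{Var}_\pi G\le\pi(q'W^{-1}q+z'D^{-1}z). \tag{22}$$

Take $G=|u|^2/2$ and $q_e=u_{i(e)}/N_{i(e)}$. Then $z$ vanishes on rows. On column $j$ it equals $\sum_ic_{ij}u_i/N_i$, where $c_{ij}$ is the cell count. Since cell counts are bounded, (22) gives
$$E\operatorname{Var}_\pi G\le C\sum_i1/N_i=o(m).$$
The same argument applies to columns. Hence $E\operatorname{Var}_\pi T_1\to0$ in both variance directions.

By (3), the formula for $T_2$ and polarization,
$$K=\operatorname{diag}\big(K_{\beta\beta},\,1/(2\sigma_0^4),\,1/(2\tau_0^4)\big)+o_P(1),$$
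and the variance coordinates of $S$ equal the corresponding $T_1$ up to $o_P(1)$. Now (C2) gives
$$\sqrt m(\hat\sigma^2-\sigma_0^2)=m^{-1/2}\sum_i(u_i^2-\sigma_0^2)+o_P(1),$$
and likewise for $\hat\tau^2$.

For the last assertion, put $V=\sigma_0^2/m+\tau_0^2/n$. Then $J=N/(1+N/m+N/n)\asymp1/V$. The identities (3) hold for any decomposition of $Xa$. For $a=1$, choose $\rho=0$, and let $\alpha$ equal $\sigma_0^2/(mV)$ on rows and $-\tau_0^2/(nV)$ on columns. Then $T_1=(\bar u+\bar v)/V$ and $T_2=-1/V$.

Here $\nabla T_1=Z'\mathbf 1/(NV)$, so (22) gives $E\operatorname{Var}_\pi T_1\le C/(NV^2)=o(1/V)$. Therefore $\hat\mu-\mu_0=\bar u+\bar v+o_P(\sqrt V)$. The central limit theorem completes the proof, since a centered Gaussian variable is uncorrelated with its square. ∎

**Scope.** The proofs use the logit link and the presence of exactly two crossed factors. Theorem 2 assumes a compact parameter set. Its conclusions also hold for the unrestricted MLE whenever that estimator is consistent, because the two estimators then coincide with probability tending to one.
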